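\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{satz}{Theorem}
\renewcommand{\thesatz}{\Alph{satz}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\bf Critical sets of complete analytic functions, Bergman spaces\\[2mm]
and the Gauss map of complete minimal surfaces}
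\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{13.5cm}\small
{\bf Abstract.} By a theorem of Kraus, the critical sets of bounded analytic functions in the unit disk are the zero sets of the Bergman space $\A^2_1$. We settle the opposite extreme. A sequence is the critical set of an analytic function $f$ for which $|f'(z)|\,|dz|$ is complete if and only if it is not a zero set of the Bergman space $\A^1$. More generally, we determine when a conformal metric of nonpositive curvature on the disk can be made complete without changing its curvature measure. It follows that a meromorphic function in the disk is the Gauss map of a complete minimal surface in $\R^3$ if and only if it is not a quotient of two square integrable analytic functions.
\end{minipage}
\end{center}

\section{Introduction}

An analytic function $f$ in the unit disk $\D$ pulls the Euclidean metric back to the pseudometric $|f'(z)|\,|dz|$. The zeros of this pseudometric, repeated according to multiplicity, form the critical set of $f$. We write $\A^p_\alpha$ for the Bergman space of analytic functions $F$ in $\D$ with
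\[
\iint_\D |F(z)|^p(1-|z|^2)^\alpha\,dA(z)<\infty ,
\]
and $\A^p=\A^p_0$. Our model is the following result of Kraus \cite{Kra}.

\begin{satz}\label{thm:A}
For a sequence $(z_j)$ in $\D$ the following are equivalent.
\begin{itemize}
\item[(a)] $(z_j)$ is the critical set of a bounded analytic function.
\item[(b)] $(z_j)$ is the critical set of an indestructible Blaschke product.
\item[(c)] $(z_j)$ is the zero set of a function in $\A^2_1$.
\end{itemize}
\end{satz}

Boundedness limits the number of critical points. We study a condition which forces critical points to exist. Call $f$ {\it complete} if every path that leaves all compact subsets of $\D$ is mapped onto a curve of infinite length. A complete function without critical points would be a covering map from $\D$ onto $\C$, which is impossible. Our first result says exactly how many critical points are needed.

\begin{theorem}\label{thm:crit}
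For a sequence $(z_j)$ without accumulation points in $\D$ the following are equivalent.
\begin{itemize}
\item[(a)] $(z_j)$ is the critical set of a complete analytic function.
\item[(b)] $(z_j)$ is not the zero set of a function in $\A^1$.
\item[(c)] The only function in $\A^1$ vanishing on $(z_j)$, with the given multiplicities, is $0$.
\end{itemize}
\end{theorem}

The equivalence of (b) and (c) is due to Horowitz \cite{Hor}. The known density conditions for Bergman zero sets \cite{HKZ} thus become conditions on complete functions.

The same argument answers a classical question about minimal surfaces. The Gauss map of a conformal minimal immersion $\D\to\R^3$, followed by stereographic projection, is a meromorphic function. Which functions arise from {\it complete} immersions?

\begin{theorem}\label{thm:gauss}
For a nonconstant meromorphic function $g$ in $\D$ the following are equivalent.
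\begin{itemize}
\item[(a)] $g$ is the Gauss map of a complete conformal minimal immersion $\D\to\R^3$.
\item[(b)] $g$ is not a quotient of two functions in $\A^2$.
\end{itemize}
\end{theorem}

Many necessary conditions for (a) are known. Osserman \cite{Oss} showed that $g$ cannot be of bounded characteristic. Xavier \cite{Xav} used an integrability argument to prove that $g$ omits at most six values. Fujimoto \cite{Fuj} reduced six to four, which is sharp by examples of Voss \cite{Voss}. Weitsman and Xavier \cite{WX} found further function theoretic restrictions. Our proof of (a) $\Rightarrow$ (b) is short and belongs to this tradition; it gives Fujimoto's theorem in a few lines (Remark \ref{rem:fuj}).

The main point is the converse. If completeness is not required, every meromorphic function is a Gauss map, even on an arbitrary open Riemann surface \cite{AFL}. The homotopy type of the space of Gauss maps of complete surfaces was determined in \cite{AL}. We know of no earlier criterion that decides whether a given function belongs to this space. The usual way of achieving completeness, which goes back to Jorge and Xavier \cite{JX}, changes the Gauss map. Here it has to stay fixed. One consequence involves only the Nevanlinna characteristic $T(r,g)$.

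\begin{corollary}\label{cor:T}
If $g$ is meromorphic in $\D$ and $\int_0^1e^{2T(r,g)}\,dr=\infty$, then $g$ is the Gauss map of a complete conformal minimal immersion $\D\to\R^3$.
\end{corollary}

This covers every function of positive order. An example is $\exp((1-z)^{-3})$, although it is analytic across all points of the unit circle but one.

\subsection*{Complete metrics with prescribed curvature measure}

By a {\it density} we mean a continuous function $\lambda\ge0$ with isolated zeros such that $\log\lambda$ is subharmonic. Then $\lambda(z)\,|dz|$ is a conformal pseudometric of nonpositive curvature, with curvature measure $-\Delta\log\lambda$. Two densities have the same curvature measure precisely when they differ by a factor $e^h$ with $h$ harmonic. Theorems \ref{thm:crit} and \ref{thm:gauss} are special cases of the next result.

\begin{theorem}\label{thm:main}
For a density $\lambda$ on $\D$ the following are equivalent.
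\begin{itemize}
\item[(a)] $\lambda e^h|dz|$ is complete for some harmonic function $h$ in $\D$.
\item[(b)] $\lambda e^h|dz|$ is complete for all $h$ in a dense $G_\delta$ set of harmonic functions, in the topology of locally uniform convergence.
\item[(c)] $\iint_\D\lambda e^h\,dA=\infty$ for every harmonic function $h$.
\item[(d)] $\iint_\D\lambda e^\phi\,dA=\infty$ for every subharmonic function $\phi\not\equiv-\infty$.
\end{itemize}
\end{theorem}

In the Berger--Nirenberg problem studied in \cite{Kra} one prescribes the curvature function. Here one prescribes the curvature measure and asks for completeness. No growth or symmetry assumption is made.

\subsection*{Distances and a nonlinear boundary condition}

We have to turn the size of an integral into a lower bound for the length of {\it every} path. The first tool is an inequality that holds in nonpositive curvature. Let $\T=\partial\D$, and let $d_\lambda$ denote the distance defined by $\lambda(z)\,|dz|$.

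\begin{theorem}\label{thm:GH}
There is an absolute constant $C$ such that every density $\lambda$ on $\D$ which is continuous on $\overline\D$ satisfies
\[
\iint_\D\lambda\,dA\le C\int_\T d_\lambda(0,\zeta)\,|d\zeta| .
\]
\end{theorem}

For $\lambda=|f'|$ with $f$ univalent this follows from the Gehring--Hayman theorem \cite{GH}; see \cite{BKR} for densities with Harnack and volume growth bounds. We assume neither of these bounds.

The second tool is a free boundary problem in the style of Beurling \cite{Beu,BKRW}, in which the boundary values of the metric depend on its own distance function. Its solution places all boundary points at comparable distance from the origin. Under (c), Theorem \ref{thm:GH} forces these solutions, taken on an exhaustion of $\D$, to collapse in the interior. We then use pieces of the collapsing metrics to close finitely many gaps in an explicit barrier. The use of long thin channels at widely separated scales was suggested by examples of Barth, Brannan and Hayman \cite{BBH}.

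A Beurling type condition also gives a vector valued form of the equivalence (a) $\Leftrightarrow$ (c) in Theorem \ref{thm:A}, see Theorem \ref{thm:bdd}. Altogether we obtain the following picture.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|p{5.2cm}|p{4.6cm}|}\hline
 & {\bf bounded} & {\bf complete}\\\hline
{\bf critical set} & zero set of $\A^2_1$ & not a zero set of $\A^1$\\\hline
{\bf Gauss map} & quotient of $\A^4_1$ functions without common zeros & not a quotient of $\A^2$ functions\\\hline
\end{tabular}
\end{center}

Section \ref{sec:metrics} contains the implication (a) $\Rightarrow$ (d) of Theorem \ref{thm:main} and the proof of Theorem \ref{thm:GH}. The boundary value problem is solved in Section \ref{sec:bvp}. Section \ref{sec:constr} is the construction, and Section \ref{sec:proofs} concludes the proofs. We write $B(\xi,r)$ for an open disk, $D_r=B(0,r)$, and $P[U]$ for the Poisson integral of $U$. Paths are locally rectifiable. The letters $c$ and $C$ denote positive constants that may change from line to line.

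\section{Conformal metrics of nonpositive curvature}\label{sec:metrics}

\subsection{Completeness}

By the Hopf--Rinow theorem for locally compact length spaces \cite[I.3.7]{BH}, $\lambda(z)\,|dz|$ is complete on $\D$ if and only if $d_\lambda(0,z)\to\infty$ as $|z|\to1$.

\begin{lemma}\label{lem:nec}
In Theorem \ref{thm:main}, (a) implies (d).
\end{lemma}

\begin{proof}
Let $\lambda e^h|dz|$ be complete, and suppose $Q=\iint\lambda e^\phi\,dA<\infty$. Put $\psi=\phi-h$. Choose $p$ with $\psi(p)>-\infty$ and a closed disk $\overline{B(p,2\delta)}\subset\D$. Let $d$ be the distance from this disk in the complete metric.

For $R>0$ the function $(1-d/R)^+$ has compact support, and its gradient is at most $\lambda e^h/R$. Since $e^\psi$ is locally bounded, mollification gives a smooth compactly supported $\chi$ with $\chi=1$ on $B(p,\delta)$ and
\[
\iint e^\psi|\nabla\chi|\,dA\le 2Q/R .
\]
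For almost every $t\in(0,1)$ the set $\{\chi=t\}$ contains a smooth Jordan curve $\Gamma$ surrounding $B(p,\delta)$. Let $\varphi$ map $\D$ conformally onto its interior, with $\varphi(0)=p$. As $e^{\psi\circ\varphi}|\varphi'|$ is subharmonic,
\[
\int_\Gamma e^\psi|dz|\ge2\pi e^{\psi(p)}|\varphi'(0)|\ge2\pi\delta e^{\psi(p)} .
\]
The coarea formula gives $2\pi\delta e^{\psi(p)}\le2Q/R$, which is false for large $R$.
\end{proof}

\subsection{A two constants theorem for lengths}

We write $\omega(z,E,G)$ for harmonic measure. Let $\HH$ be the upper half plane and $\|w\|=\max\{|\Re w|,\Im w\}$.

\begin{lemma}\label{lem:cross}
There are absolute constants $C$ and $\vartheta\in(0,1)$ with the following property. Let $\nu$ be a density on $\HH$, continuous on $\HH\cup\R$, with $\nu(w)\le M(\Im w)^{-4}$ for $|w|\le10$. If a path in $\HH\cup\R$ of $\nu$--length $\ell$ joins $\{\|w\|\ge2\}$ to $\{\|w\|\le1\}$, then
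\[
\nu(4i)\le C\,\ell^{\vartheta}M^{1-\vartheta}.
\]
\end{lemma}

\begin{proof}
We may assume $\ell<M$. By continuity we may also assume that the path is a simple polygonal arc in $\HH$, in general position. After its last entry into $\{\|w\|<2\}$ it crosses one of the rectangles
\[
(1,2)\times(0,2),\qquad(-2,-1)\times(0,2),\qquad(-2,2)\times(1,2)
\]
from one long side to the other. Let $\Gamma$ be this crossing. In the first case put
\[
G=\big((1,2)\times(0,5)\big)\cup\big((-1,2)\times(3,5)\big),\qquad\Sigma=[1,2],
\]
and in the second case take the mirror images. In the third case put $\Sigma=\{-2\}\times[1,2]$ and
\[
G=\big((-2,4)\times(1,2)\big)\cup\big((3,4)\times(1,5)\big)\cup\big((-1,4)\times(3,5)\big).
\]
Then $\Gamma$ is a crosscut of $G$ separating $B(4i,1)$ from the side $\Sigma$. Let $\Omega$ be the component of $G\setminus\Gamma$ containing $4i$. By the maximum principle,
\[
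t:=\omega(4i,\Gamma,\Omega)\ge\omega(4i,\Sigma,G)\ge\vartheta ,
\]
where $\vartheta$ is the least of the three possible values of the middle term.

The density $\tilde\nu=\nu\,|w^2-1|^4|w^2-4|^4$ is at most $CM$ on $\partial G\setminus\R$ and at most $C\nu$ on $\Gamma$. Let $\varphi:\D\to\Omega$ be conformal with $\varphi(0)=4i$, so that $|\varphi'(0)|\ge1$. Since $\Omega$ is a polygon, $\log|\varphi'|$ is the Poisson integral of its boundary values. Hence $\log(\tilde\nu\circ\varphi\,|\varphi'|)$ satisfies the submean inequality on $\T$. We apply Jensen's inequality separately on $\varphi^{-1}(\Gamma)$ and on its complement, and obtain
\[
\tilde\nu(4i)\le\Big(\frac{C\ell}{t}\Big)^{t}\Big(\frac{CM}{1-t}\Big)^{1-t}\le2C\,\ell^tM^{1-t}\le2C\,\ell^\vartheta M^{1-\vartheta}.\qedhere
\]
\end{proof}

We transfer the lemma to the disk by the M\"obius maps
\begin{equation}\label{eq:S}
S_{\zeta,t}(w)=\zeta\,\frac{4i-tw}{4i+tw},\qquad\zeta\in\T,\quad0<t\le1 .
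\end{equation}
They map $\HH$ onto $\D$, and send $0$ to $\zeta$ and $4i$ to $\zeta(1-t)/(1+t)$.

\subsection{Proof of Theorem \ref{thm:GH}}

We use a maximal function and absorption, as in the work of Fefferman and Stein \cite{FS}. Let $\varrho$ be the hyperbolic distance of curvature $-1$, and put
\[
E(z)=(1-|z|^2)\lambda(z),\qquad E^*(z)=\sup_{z'\in\D}E(z')e^{-3\varrho(z,z')},\qquad d\mu=\frac{dA}{1-|z|^2}.
\]
Thus $\iint E\,d\mu=\iint\lambda\,dA<\infty$.

Write $dA_{\rm hyp}=(1-|z|^2)^{-2}dA$. Since $\lambda$ is subharmonic, $E(z')$ is at most a constant times the mean of $E$ over the hyperbolic unit disk about $z'$. Therefore
\[
E^*(z)\le C\iint E(z')e^{-3\varrho(z,z')}\,dA_{\rm hyp}(z').
\]
We have $1-|z|^2\le C(1-|z'|^2)e^{\varrho(z,z')}$, and $e^{-2\varrho(\cdot,z')}$ is integrable with respect to $dA_{\rm hyp}$. So Fubini's theorem gives
\begin{equation}\label{eq:max}
\iint E^*\,d\mu\le C\iint E\,d\mu .
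\end{equation}

Fix $\zeta\in\T$ and a path in $\overline\D$ from $0$ to $\zeta$, of $\lambda$--length $\ell$. Let $\ell_t$ be the length of its part in $S_{\zeta,t}(\{1\le\|w\|\le2\})$. Since $S_{\zeta,t}(w)=S_{\zeta,1}(tw)$,
\[
\int_0^1\ell_t\,\frac{dt}t\le\ell\log2 .
\]
Let $r=(1-t)/(1+t)$. The pullback of $\lambda$ under $S_{\zeta,t}$ is $\nu(w)=E(S_{\zeta,t}(w))/(2\Im w)$. It satisfies the hypothesis of Lemma \ref{lem:cross} with $M=CE^*(r\zeta)$. Hence
\[
E(r\zeta)\le C\,\ell_t^{\vartheta}\,E^*(r\zeta)^{1-\vartheta}.
\]
We have $|dt/t|=2\,dr/(1-r^2)$. H\"older's inequality and passage to the infimum over all paths give
\[
\int_0^1E(r\zeta)\frac{r\,dr}{1-r^2}\le C\,d_\lambda(0,\zeta)^\vartheta\Big(\int_0^1E^*(r\zeta)\frac{r\,dr}{1-r^2}\Big)^{1-\vartheta}.
\]
Integrate over $\zeta$, and use H\"older's inequality and \eqref{eq:max}. This gives
\[
\iint E\,d\mu\le C\Big(\int_\T d_\lambda(0,\zeta)\,|d\zeta|\Big)^\vartheta\Big(\iint E\,d\mu\Big)^{1-\vartheta},
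\]
and the theorem follows.\hfill$\blacksquare$

\section{A boundary value problem for the distance function}\label{sec:bvp}

\begin{proposition}\label{prop:equal}
Let $\lambda$ be a density on $\D$ which is continuous on $\overline\D$ and positive on $\T$. There is a function $h$, continuous on $\overline\D$ and harmonic in $\D$, such that
\[
\tfrac1{12}\le d_{\lambda e^h}(0,\zeta)\le2\qquad\text{for all }\zeta\in\T .
\]
\end{proposition}

\begin{proof}
Choose $\delta\in(0,1/4)$ so that $\log\lambda-P[\log\lambda]\ge-\log2$ for $|z|\ge1-\delta$. For $U\in C(\T)$ put
\[
\lambda_U=\lambda\exp P[U-\log\lambda],\qquad d_U(\zeta)=d_{\lambda_U}(0,\zeta),
\]
where paths may run in $\overline\D$. Then $\lambda_U=e^U$ on $\T$, and so $|d_U'|\le e^U$ almost everywhere on $\T$. The map
\[
U\longmapsto\frac1\delta\big(1-\min\{d_U,2\}\big)
\]
sends the ball $\|U\|_\infty\le1/\delta$ continuously into an equicontinuous subset of itself. By Schauder's theorem it has a fixed point $U$. For this function
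\begin{equation}\label{eq:lip}
|(e^{-U})'|=e^{-U}|U'|\le1/\delta\quad\text{almost everywhere.}
\end{equation}

If $U<0$ on $\T$, then $d_U>1$. But then $\lambda_U<1$ by the maximum principle, and so $d_U<1$. Hence $\max U\ge0$, and \eqref{eq:lip} yields $e^{-U}\le1+\pi/\delta$. Therefore
\[
\min\{d_U,2\}=1-\delta U\le1+\delta\log(1+\pi/\delta)<2 .
\]
This is the upper bound.

For the lower bound we may assume $d_U(\zeta)\le1/2$. Then $e^{-U(\zeta)}\le\kappa:=e^{-1/(2\delta)}$. By \eqref{eq:lip}, for $\xi\in\T$,
\[
e^{-U(\xi)}\le\kappa+\frac{\pi}{2\delta}|\xi-\zeta|\le\frac3\delta\,|1+\delta\kappa-\bar\zeta\xi| .
\]
The logarithm of the last expression is harmonic on $\overline\D$. It follows that
\[
\lambda_U(z)\ge\frac{\delta}{6(\delta\kappa+|z-\zeta|)}\qquad\text{for }z\in\overline\D,\ |z-\zeta|\le\delta .
\]
Every path from $0$ to $\zeta$ thus has length at least
\[
\frac\delta6\int_0^\delta\frac{dx}{\delta\kappa+x}\ge\frac\delta6\log\frac1\kappa=\frac1{12}.\qedhere
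\]
\end{proof}

\begin{lemma}\label{lem:collapse}
Suppose $\lambda$ satisfies (c) of Theorem \ref{thm:main}. Then there are radii $r_n\to1$, functions $h_n$ harmonic in $D_{r_n}$ and continuous on its closure, numbers $a_n\to\infty$, and a positive harmonic function $q$ in $\D$ with $q(0)=1$, such that the following hold for $\lambda_n=\lambda e^{h_n}$.
\begin{itemize}
\item[(i)] Every path from $0$ to $\partial D_{r_n}$ in $\overline{D_{r_n}}$ has $\lambda_n$--length at least $1/12$.
\item[(ii)] $\lambda_n(z)\le C(r_n-|z|)^{-2}$.
\item[(iii)] $h_n/a_n\to-q$ locally uniformly in $\D$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $r_n\to1$ with $\lambda>0$ on $\partial D_{r_n}$, and apply Proposition \ref{prop:equal} in $D_{r_n}$. This gives (i). Theorem \ref{thm:GH} gives $\iint_{D_{r_n}}\lambda_n\,dA\le C$, and (ii) follows by subharmonicity.

Apply (ii) on circles where $\lambda>0$. The maximum principle shows that the $h_n$ are locally uniformly bounded above. If a subsequence of $h_n(0)$ were bounded below, Harnack's theorem and Fatou's lemma would produce a harmonic $h$ with $\iint\lambda e^h\,dA<\infty$. Hence $a_n:=-h_n(0)\to\infty$. By Harnack's theorem again, a subsequence of $-h_n/a_n$ converges to a harmonic function $q\ge0$ with $q(0)=1$.
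\end{proof}

\section{Construction of complete metrics}\label{sec:constr}

Throughout this section $\lambda$ satisfies (c) of Theorem \ref{thm:main}, and we keep the notation of Lemma \ref{lem:collapse}. Our aim is the following approximation result.

\begin{proposition}\label{prop:runge}
Let $K\subset\D$ be compact, $0<\eps<1$ and $L>0$. There are a harmonic polynomial $H$ and a radius $R<1$ such that $|H|<4\eps$ on $K$ and every path from $0$ to $\partial D_R$ has $\lambda e^H$--length at least $L/e$.
\end{proposition}

We use two consequences of Beurling's projection theorem \cite[Chapter III.9]{GM}. Let $G$ be a bounded simply connected domain, $\xi\in\partial G$ and $0<r\le R/2$. There are absolute constants $C$ and $c_0>0$ such that:
\begin{itemize}
\item[(B1)] At points of $G\cap B(\xi,r)$, the harmonic measure of $G\cap\partial B(\xi,R)$ in $G\cap B(\xi,R)$ is at most $\min\{C\sqrt{r/R},\,1-c_0\}$.
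\item[(B2)] If $z\in G\setminus B(\xi,R)$, then $\omega(z,\partial G\cap B(\xi,r),G)\le C\sqrt{r/R}$.
\end{itemize}
We also use an elementary observation repeatedly.
\begin{itemize}
\item[(W)] Suppose a density is at least $\Lambda$ on a union $S$ of components of $G\cap B(\xi,2\tau)$. Then a path in $G$ from outside $B(\xi,2\tau)$ to $S\cap B(\xi,\tau)$ has length at least $\Lambda\tau$.
\end{itemize}

\subsection{A barrier with finitely many gaps}\label{sec:barrier}

Choose $\rho<1$ with $K\subset D_\rho$ and $\lambda>0$ on $\partial D_\rho$. For $m\ge2$ let $b(z)=(z/\rho)^m$, and let $\zeta_1,\dots,\zeta_m$ be the solutions of $b=1$. Define
\begin{equation}\label{eq:h0}
h_0=m-m\Re\frac{1+b}{1-b}-4\log|1-b|=m-\sum_{j=1}^m\Re\frac{\zeta_j+z}{\zeta_j-z}-4\log|1-b| .
\end{equation}
On $K$ we have $|h_0|\le Cm|b|$, which tends to $0$ as $m\to\infty$.

Let $\xi\in\partial D_\rho$ with $x=|1-b(\xi)|>0$, and put $\tau=\rho x^2/(16m^2)$. On $D_\rho\cap B(\xi,2\tau)$ we have $|b-b(\xi)|\le x^2/(8m)$. Hence
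\[
x/2\le|1-b|\le2x,\qquad m\,\frac{1-|b|^2}{|1-b|^2}\le1,\qquad e^{h_0}\ge e^{m-1}(2x)^{-4}
\]
there. Thus $\tau\lambda e^{h_0}\ge ce^m/m^2$ for large $m$, with $c$ independent of $m$ and $\xi$. We fix $m$ so large that $|h_0|<\eps$ on $K$ and
\begin{equation}\label{eq:wall0}
\tau\lambda e^{h_0}\ge e^2L\quad\text{on }D_\rho\cap B(\xi,2\tau)
\end{equation}
for all such $\xi$. Since $x\le m|\xi-\zeta_j|/\rho$, we also have $2\tau\le|\xi-\zeta_j|/4$ for every $j$.

By (W), short paths can leave $D_\rho$ only at the points $\zeta_j$. It remains to close these gaps.

\subsection{Caps}

In the next lemma $w$ is a M\"obius coordinate, and subsets of its domain are described by their $w$--values.

\begin{lemma}\label{lem:cap}
Let $X\subset\D$ be the closure of a Jordan domain. Suppose that $Q=\{|w|\le2\}$ is a closed disk in $\D$ on which $\lambda>0$, and that $X\cap Q=Q\cap\{\Im w\le0\}$. Let $Q^+$ be the open upper half of $Q$. For all large $n$ there are a Jordan domain $V_n\supset Q^+$, with $\overline{V_n}\subset\D$ and $\overline{V_n}\cap X=[-2,2]$, and a harmonic function $u_n$ in $V_n$ with the following properties. The constants do not depend on $n$.
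\begin{itemize}
\item[(i)] $u_n$ vanishes on $(-2,2)$. The number $A_n=-\partial u_n/\partial(\Im w)$ at $w=0$ tends to $+\infty$, and $|u_n|\le CA_n$ on $Q^+$.
\item[(ii)] Each point of $\partial V_n\setminus(-\frac34,\frac34)$ has a neighborhood $N$ such that every path in $V_n$ from $\{|w|\le\frac12\}$ to $N$ has $\lambda e^{u_n}$--length at least $cA_n^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma$ be the Herglotz measure of $q$. Choose an open arc $I\subset\T$ of length less than $\pi$ with $\sigma(I)>0$, such that the radii to its endpoints $\xi_1,\xi_2$ contain no zero of $\lambda$, except possibly $0$.

Join $Q^+$ to a sector $\{r\xi:\xi\in I,\ r_0<r<1\}$ by a thin corridor in $\D\setminus X$. This gives a Jordan domain $V$, bounded by $\overline I$ and a crosscut $\gamma$ of $\D$. We arrange that $\overline V\cap X=[-2,2]$ and that $\lambda>0$ on $\gamma$. Put $V_n=V\cap D_{r_n}$.

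Let $t>0$ be small; it will be fixed independently of $n$. Put
\[
\Sigma=\partial V\cap\big(B(\xi_1,4t)\cup B(\xi_2,4t)\big).
\]
Let $k_n$ be the bounded harmonic function in $V$ with boundary values
\[
a_nt^{-3/2}\ \text{ on }\Sigma,\qquad-h_n\ \text{ on }\gamma\setminus\Sigma,\qquad0\ \text{ on }I\setminus\Sigma .
\]
By Lemma \ref{lem:collapse}(iii), $k_n\ge0$ for large $n$. Moreover, $k_n/a_n$ converges uniformly to the function $k$ with boundary values $t^{-3/2}$, $q$ and $0$ on the same three sets. We set $u_n=h_n+k_n$.

\smallskip
{\it Proof of (i).} Clearly $u_n=0$ on $(-2,2)$ and $|u_n|\le Ca_n$ on $Q^+$. By reflection, $A_n/a_n$ tends to the inner normal derivative of $q-k$ at $w=0$. We show that this is positive for small $t$.

Choose a closed arc $I_0\subset I$ with $\sigma(I_0)>0$, and let $q_0$ be the Poisson integral of $\sigma|_{I_0}$. Let $R_0$ solve the Dirichlet problem in $V$ with data $q_0$ on $\gamma$ and $0$ on $I$. Then $p=q_0-R_0$ is nonnegative and vanishes on $\gamma$. It does not vanish identically, for otherwise $q_0$ would tend to $0$ on all of $\T$. Hence $p$ has a positive inner normal derivative at $w=0$, which does not depend on $t$.

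The function $q-q_0+R_0+t^{-3/2}\omega(\cdot,\Sigma,V)-k$ is bounded below and has nonnegative lower boundary limits, except at finitely many points. So
\[
q-k\ge p-t^{-3/2}\omega(\cdot,\Sigma,V).
\]
The domain $V$ has right angles at $\xi_1$ and $\xi_2$. Therefore $\omega(\cdot,\Sigma,V)=O(t^2)$ on $Q^+$, and by reflection the same holds for its normal derivative at $w=0$. This proves the claim for small $t$. In particular $A_n$ is comparable to $a_n$.

\smallskip
{\it Proof of (ii).} There are three kinds of boundary points.

First, let $\xi\in\partial D_{r_n}$. We have $\lambda e^{u_n}\ge\lambda_n$, and $\lambda_n\to0$ locally uniformly in $\D$. By Lemma \ref{lem:collapse}(i), paths from $\{|w|\le\frac12\}$ to a small neighborhood of $\xi$ have length at least $1/13$ when $n$ is large.

Second, let $\xi\in B(\xi_i,t/3)$. A path in $V_n$ from $\{|w|\le\frac12\}$ to this disk has a subarc in $\overline{B(\xi_i,2t)}$ which starts on its boundary and ends in $B(\xi_i,t/3)$. Pull $\lambda_n$ back by the map $r_nS_{\xi_i,t}$, see \eqref{eq:S}. For large $n$ the subarc becomes a path as in Lemma \ref{lem:cross}. By Lemma \ref{lem:collapse}(ii) we may take $M$ independent of $n$. The point $4i$ corresponds to $r_nz_t$, where $z_t=\xi_i(1-t)/(1+t)$. We have $\lambda(z_t)>0$ and, by Harnack's inequality, $q(z_t)\le1/t$. So for large $n$ the $\lambda_n$--length of the subarc is at least
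\[
\exp\big(-2a_n/(\vartheta t)\big).
\]
By (B1), $k_n\ge c_0a_nt^{-3/2}$ on $V\cap B(\xi_i,2t)$. We take $t$ so small that $c_0t^{-1/2}\ge2/\vartheta$. Then the $\lambda e^{u_n}$--length is at least $1$.

Third, let $\xi\in\gamma$ lie outside the disks $B(\xi_i,t/3)$. On the part of $\gamma\cap\Sigma$ outside the disks $B(\xi_i,t/4)$ we have $q\le8/t$. If $t\le1/81$, it follows that $u_n\ge0$ there for large $n$. On $\gamma\setminus\Sigma$ we have $u_n=0$. Also $u_n\ge h_n\ge-Ca_n$ on each compact subset of $\D$. Now (B1) gives $u_n(z)\ge-Ca_n|z-\xi|^{1/2}$ near $\xi$, uniformly in $\xi$. Hence $\lambda e^{u_n}\ge c$ on $V_n\cap B(\xi,2a_n^{-2})$, and (W) completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:runge}}

{\it Attaching the caps.} We treat $\zeta_1,\dots,\zeta_m$ in turn. Suppose that caps $V^1,\dots,V^{j-1}$ have been chosen and that
\[
X=\overline{D_\rho}\cup\overline{V^1}\cup\dots\cup\overline{V^{j-1}}
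\]
is the closure of a Jordan domain. Use the coordinate
\[
w=\frac{a(\zeta_j-z)}{i(\zeta_j+z)},
\]
in which $D_\rho$ is the lower half plane. Take $a>0$ so large that $Q_j=\{|w|\le2\}$ is a small disk in $\D$ which misses $K\cup\{0\}$, the zeros of $\lambda$, the other points $\zeta_i$, and the earlier sets $Q_i\cup\overline{V^i}$. By \eqref{eq:h0},
\[
h_0=-a\Im\frac1w-4\log|w|+\beta(w),
\]
with $\beta$ harmonic near $Q_j$.

Apply Lemma \ref{lem:cap}. We shall choose a small $\delta_j>0$, with $B(\zeta_j,\delta_j)\subset\{|w|<1/8\}$, and then a large $n$. Write $V^j=V_n$, $u=u_n$, $A=A_n$, and define $s>0$ by
\[
As^2=4a .
\]
Thus $s\to0$ as $n\to\infty$. We join $V^j$ to $D_\rho$ through the window $(-s,s)$. The set $X\cup\overline{V^j}$ is again the closure of a Jordan domain, so the process can be continued.

Let $O$ be the union of $D_\rho$, the $m$ caps and the $m$ windows. It is a simply connected domain with closure in $\D$. In what follows, the constants belonging to the $j$th cap depend neither on its index $n$ nor on the later caps.

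\smallskip
{\it The model at a window.} Let $J$ be the conformal map of the plane, slit along $(-\infty,-s]$ and $[s,\infty)$, onto $\HH$ which is determined by
\[
w=J+\frac{s^2}{4J}.
\]
It maps the upper half plane into $\{|J|>s/2\}$ and the lower half plane into $\{|J|<s/2\}$. On $O\cap\{|w|\le1\}$ define the harmonic function
\[
\Theta=u\circ J+4\log\frac{4|J|}{s^2}+\beta .
\]
By Lemma \ref{lem:cap}(i) and reflection, for $|w|\le3/2$,
\begin{equation}\label{eq:u}
u(w)=-A\Im w+O(A|w|^2),\qquad|\nabla u(w)|\le CA .
\end{equation}
On any fixed annulus $\delta\le|w|\le1$ we have $J=w+O(s^2)$ in the upper half and $J=\frac{s^2}{4w}(1+O(s^2))$ in the lower half. Consequently
\begin{equation}\label{eq:match}
\Theta=h_0+O(s^2)\ \text{ in the lower half},\qquad
\Theta=u+8\log\frac1s+O(1)\ \text{ in the upper half}.
\end{equation}
Both branches of $J$ continue analytically to $|w|>s$. So the same error bounds hold for the first derivatives.

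\smallskip
{\it Gluing.} Define $\tilde h$ on $O$ as follows. Outside the disks $\{|w|<1/2\}$ it equals $h_0$ in $D_\rho$ and $u+8\log(1/s)$ in each cap. On $\{|w|\le1/4\}$ it equals $\Theta$. In between we interpolate with a fixed smooth cutoff function. By \eqref{eq:match}, $\Delta\tilde h$ is $O(s^2)$ on the lower half of the annulus $1/4\le|w|\le1/2$ and $O(1)$ on the upper half. It vanishes outside these $m$ annuli.

Let $v_j^-$ and $v_j^+$ be the Green potentials in $O$ of the two parts of $\Delta\tilde h$ at $\zeta_j$, normalized so that
\[
h=\tilde h+\sum_j(v_j^-+v_j^+)
\]
is harmonic in $O$. Comparison with the Green function of $\D$ gives
\[
|v_j^-|\le C_js^2,\qquad|v_j^+|\le C_j ,
\]
where $C_j$ does not depend on $\delta_j$.

Let $O_j$ be $O$ with the $j$th cap and its window removed. In this simply connected domain $v_j^+$ is harmonic, and its boundary values vanish except on the window. By (B2), $v_j^+$ tends to $0$ uniformly on $O_j\setminus B(\zeta_j,\delta_j/2)$ as $s\to0$. Once $\delta_j$ is given, we can therefore take $n$ so large that the window lies in $B(\zeta_j,\delta_j/2)$ and
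\begin{align*}
|v_j^-|+|v_j^+|&<\eps/m&&\text{on }O_j\setminus B(\zeta_j,\delta_j/2),\\
|\tilde h-h_0|&<\eps&&\text{on }(D_\rho\cap Q_j)\setminus B(\zeta_j,\delta_j/2).
\end{align*}
It follows that
\begin{equation}\label{eq:close}
|h-h_0|<2\eps\ \text{ on }D_\rho\setminus\bigcup_jB(\zeta_j,\delta_j/2),\qquad
|h-\tilde h|\le2C_j+1\ \text{ on }O\cap(Q_j\cup V^j).
\end{equation}

\smallskip
{\it The boundary of $O$ is far from the origin.} We claim that each $\xi\in\partial O$ has a neighborhood which cannot be reached from $0$, within $O$, by a path of $\lambda e^h$--length less than $L$. Points on the slits $[-2,-s]$ and $[s,2]$ have two sides, and we consider each side. In Cases 2 and 3 we identify $\xi$ with its $w$--value and measure radii in $w$. This changes lengths only by a factor depending on $j$.

{\it Case 1: $\xi$ is approached from $D_\rho$, and $|\xi-\zeta_j|\ge\delta_j$ for all $j$.} The claim follows from \eqref{eq:wall0}, \eqref{eq:close} and (W).

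{\it Case 2: $\xi$ lies in $B(\zeta_j,\delta_j)$, is approached from $D_\rho$, and $|\xi|\ge5s$.} On the lower half of the disk of radius $2|\xi|^2$ about $\xi$ we have
\[
|J|\ge cs^2/|\xi|,\qquad|J'|\le Cs^2/|\xi|^2 .
\]
Since $J$ is real on the slits, $\Im J\le Cs^2$ there. By \eqref{eq:u}, $u\circ J\ge-C$. Hence $\lambda e^h\ge c|\xi|^{-4}$, and (W) gives the lower bound $c|\xi|^{-2}$. Here $c$ is independent of $\delta_j$ and $n$. We fix $\delta_j$ so small that this bound is at least $L$.

{\it Case 3: $\xi$ lies on a slit, and either $|\xi|\le5s$, or $|\xi|<3/4$ and $\xi$ is approached from $V^j$.} Consider the disk of radius $2s^3$ about $\xi$, or its upper half if $|\xi|>5s$. We have $J(w)=sJ_1(w/s)$, where $J_1$ is the map for $s=1$. On each side of the slits, $J_1$ is H\"older continuous of order $1/2$ on bounded sets and Lipschitz away from $\pm1$. Hence $\Im J\le Cs^2$ and $|J|\ge cs$ on the set considered. By \eqref{eq:u}, \eqref{eq:match} and \eqref{eq:close}, $\lambda e^h\ge cs^{-4}$ there. Now (W) gives the lower bound $c/s$, which exceeds $L$ for large $n$.

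{\it Case 4: $\xi\in\partial V^j\setminus(-\frac34,\frac34)$ is approached from $V^j$.} A path from $0$ must enter $V^j$ through the window. After its last visit to $\{|w|\le1/2\}$ it stays in $V^j$, where $h\ge u+8\log(1/s)-C$. By Lemma \ref{lem:cap}(ii) its length is at least $cs^{-8}A^{-2}=c's^{-4}$. This exceeds $L$ for large $n$.

This proves the claim. Since $\partial O$ is compact, there is a compact set $Y\subset O$, with $K\cup\{0\}$ in its interior, such that every path in $Y$ from $0$ to $\partial Y$ has $\lambda e^h$--length at least $L$. As $O$ is simply connected, Runge's theorem gives a harmonic polynomial $H$ with $|H-h|<\eps$ on $Y$. Then $|H|<4\eps$ on $K$, and any $R<1$ with $Y\subset D_R$ has the required property.\hfill$\blacksquare$

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
The implications (b) $\Rightarrow$ (a) and (d) $\Rightarrow$ (c) are trivial, and (a) $\Rightarrow$ (d) is Lemma \ref{lem:nec}.

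Assume (c). Let $\mathcal U_L$ be the set of harmonic $h$ for which the $\lambda e^h$--distance from $0$ to some circle $\partial D_R$ exceeds $L$. This set is open. For every harmonic $h$ the density $\lambda e^h$ again satisfies (c). So Proposition \ref{prop:runge} shows that $\mathcal U_L$ is dense. By Baire's theorem $\bigcap_{L\in\mathbb N}\mathcal U_L$ is a dense $G_\delta$ set, and its elements give complete metrics.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:crit}]
Let $F_0$ be analytic with zero set $(z_j)$, and put $\lambda=|F_0|$. The moduli of the analytic functions with this zero set are the densities $\lambda e^h$, with $h$ harmonic. So (a) and (b) are statements (a) and (c) of Theorem \ref{thm:main}. Statement (d) of that theorem, with $\phi=\log|F/F_0|$, implies the present (c), which in turn implies (b).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:gauss} and Corollary \ref{cor:T}]
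Write $g=p_1/p_2$ with analytic functions having no common zeros, and put $\lambda=|p_1|^2+|p_2|^2$. This is a density. By the Weierstrass representation \cite{Oss}, the conformal minimal immersions of $\D$ with Gauss map $g$ are the maps
\begin{equation}\label{eq:W}
\Re\int F\,\big(p_2^2-p_1^2,\ i(p_2^2+p_1^2),\ 2p_1p_2\big)\,dz ,
\end{equation}
where $F$ is analytic and zero free. The induced metric is $|F|\lambda\,|dz|$. Hence (a) is statement (a) of Theorem \ref{thm:main}.

Suppose $g=g_1/g_2$ with $g_1,g_2\in\A^2$. Then $g_i=Gp_i$ for an analytic $G\not\equiv0$, and (d) of Theorem \ref{thm:main} fails for $\phi=2\log|G|$. Conversely, suppose (c) of that theorem fails for $h$. Choose an analytic $G$ with $|G|^2=e^h$. Then $Gp_1$ and $Gp_2$ belong to $\A^2$. This proves Theorem \ref{thm:gauss}.

The mean of $\log(\lambda e^h)$ over $|z|=r$ equals $2T(r,g)+O(1)$. By Jensen's inequality, $\iint\lambda e^h\,dA\ge c\int_{1/2}^1e^{2T(r,g)}dr$, and the corollary follows.
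\end{proof}

The same proof applies in every dimension, with $\lambda$ the Euclidean norm of a vector of homogeneous coordinates without common zeros. A holomorphic map $\D\to\C\mathbb P^{n-1}$ is the Gauss map of a complete holomorphic immersion $\D\to\C^n$ if and only if it has no homogeneous coordinates in $\A^1$. For maps into the null quadric, this condition characterizes the generalized Gauss maps of complete conformal minimal immersions $\D\to\R^n$.

\begin{remark}[Fujimoto's theorem]\label{rem:fuj}
Suppose a nonconstant $g$ omits five values. After a rotation these are $\alpha_1,\dots,\alpha_4,\infty$. Comparison at the punctures shows that the hyperbolic density of their complement is at least
\[
c\,(1+|w|^2)^{5/4}\prod_j|w-\alpha_j|^{-9/10}.
\]
As in \cite{Fuj}, we apply the Schwarz--Pick lemma. It gives
\[
(1+|g|^2)\,e^{\phi}\le C(1-|z|^2)^{-4/5},\qquad\phi=\tfrac45\log\Big(|g'|\prod_j|g-\alpha_j|^{-9/10}\Big).
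\]
Here $\phi$ is subharmonic and the majorant is integrable. So (d) of Theorem \ref{thm:main} fails, and $g$ is not the Gauss map of a complete minimal disk.
\end{remark}

We end with the bounded counterpart. Its case $n=1$ is due to Kraus \cite{Kra}, whose proof rests on Liouville's representation of metrics of constant curvature.

\begin{theorem}\label{thm:bdd}
Let $\mathbf f:\D\to\C^n$ be analytic with components in $\A^2_1$. There is a zero free analytic function $F$ such that $F\mathbf f$ has a bounded primitive. Consequently, a nonconstant meromorphic function is the Gauss map of a bounded conformal minimal immersion $\D\to\R^3$ if and only if it is a quotient of two functions in $\A^4_1$ without common zeros.
\end{theorem}

\begin{proof}
Fix $r<1$. Put $\mathbf f_r(z)=\mathbf f(rz)$ and $M=\max_{\overline\D}|\mathbf f_r|$. Let $\Psi$ be convex and increasing on $[0,\infty)$, and equal to $-\log(1-x)$ on a neighborhood of $[0,\tanh^2M]$.

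For $U\in C(\T)$ with $-\Psi(M^2)\le U\le0$, let $F_U$ be analytic with $\log|F_U|=P[U]$ and $F_U(0)>0$. Put $G_U(z)=\int_0^zF_U\mathbf f_r$. Since $|G_U'|\le M$, Schauder's theorem gives a $U$ with $U=-\Psi(|G_U|^2)$ on $\T$. We drop the subscript $U$.

The function $\psi=\Psi(|G|^2)$ is subharmonic, so $|F|\le e^{-\psi}$ in $\D$. Integration along radii gives $|G|\le\tanh M$. Hence $\psi=-\log(1-|G|^2)$, and
\[
\Delta\psi\le\frac{4|G'|^2}{(1-|G|^2)^2}\le4|\mathbf f_r|^2 .
\]
By Green's formula,
\[
-\log F(0)=\frac1{2\pi}\int_\T\psi\,|d\zeta|\le\frac2\pi\iint_\D|\mathbf f_r|^2\log\frac1{|z|}\,dA\le C,
\]
with $C$ independent of $r$. As $|F|\le1$ and $|G|<1$, a subsequential limit as $r\to1$ proves the first assertion, by Hurwitz's theorem.

If $g=p_1/p_2$ with $p_1,p_2\in\A^4_1$ having no common zeros, apply this to the vector in \eqref{eq:W}. Conversely, if \eqref{eq:W} is bounded, then the primitive of its integrand belongs to the Hardy space $H^2$. By the Littlewood--Paley identity the integrand belongs to $\A^2_1$. Thus $\sqrt F\,p_1$ and $\sqrt F\,p_2$ belong to $\A^4_1$.
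\end{proof}

All results above concern the disk. For other hyperbolic Riemann surfaces, Theorem \ref{thm:gauss} gives a necessary condition on the universal cover; we have not addressed the period problem that a converse would involve. We also leave open which Gauss maps are realized by a single minimal disk that is both complete and bounded.

\end{document}
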